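# Hölder regularity for arbitrary symmetric Lévy operators with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chaker and Kassmann proved a Hölder estimate and a weak Harnack inequality for nonlocal operators with measurable coefficients modelled on the symbol $\sum_k|\xi_k|^{\alpha_k}$. We replace this model by an arbitrary symmetric Lévy symbol $\psi$. We show that bounded solutions with bounded right-hand side are Hölder continuous if and only if $1+\psi(\xi)\ge c|\xi|^\alpha$ for some $c,\alpha>0$. No scaling, doubling, matching upper bound or absolute continuity is assumed. The result covers parabolic equations and degenerate second-order parts. We also prove the elliptic weak Harnack inequality in this generality, with the optimal range of exponents.

## 1. Introduction

Let $Q$ be a symmetric positive semidefinite $d\times d$ matrix. Let $\nu$ be a symmetric measure on $\mathbb R^d\setminus\{0\}$ with $\int(1\wedge|h|^2)\,d\nu<\infty$. Put
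$$\psi(\xi)=\xi\cdot Q\xi+\int(1-\cos\xi\cdot h)\,\nu(dh),\qquad \nabla_Q=Q^{1/2}\nabla .$$
Consider the divergence-form operators
$$\mathcal L_tu=\operatorname{div}\big(Q^{1/2}A(t,x)\nabla_Qu\big)+\mathrm{p.v.}\!\int\big(u(x+h)-u(x)\big)\,a(t,x,x+h)\,\nu(dh).\tag{1}$$
Here $A=A^T$ and $a(t,x,y)=a(t,y,x)$ are measurable, with $\Lambda^{-1}\le A\le\Lambda$ and $\Lambda^{-1}\le a\le\Lambda$. For $A=\mathrm{Id}$ and $a=1$ we write $\mathcal L^\psi$.

**Theorem A.** *The following are equivalent.*

1. *There are $c,\alpha>0$ with $1+\psi(\xi)\ge c|\xi|^\alpha$ for all $\xi$.*
2. *For every operator (1), every bounded weak solution of $\partial_tu-\mathcal L_tu=f$ in a cylinder, with $f$ bounded, is locally Hölder continuous.*
3. *Every bounded weak solution of $-\mathcal L^\psi u=f$ in the unit ball, with $f$ bounded, is locally Hölder continuous.*

### Previous results

Dyda and Kassmann [DK] proved Hölder estimates and a weak Harnack inequality for possibly singular kernels whose energy is comparable to that of $|\xi|^\alpha$. Chaker and Kassmann [CK] extended this to $\sum_k|\xi_k|^{\alpha_k}$. The strongest linear extension of [CK] that I know is due to Chaker, Kassmann and Weidner [CKW]. It treats parabolic equations, allows $\alpha_k=2$, and assumes Poincaré, Sobolev and tail inequalities adapted to fixed exponents $\alpha_k$ at every small scale.

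There are also general theories on doubling metric measure spaces, by Chen, Kumagai and Wang [CKuW] and, for nonlinear equations with singular measures, by Schleef [S]. Bux and Hepp [BH] treat singular measures of a fixed order with variable directions.

All these results use a doubling geometry, with estimates at every small scale. Jarohs, Kassmann and Weth [JKW] obtain a modulus of continuity for anisotropic, weakly singular kernels that have a density.

Barlow, Bass, Chen and Kassmann [BBCK] found symmetric kernels lying between two stable kernels of different orders that have discontinuous bounded harmonic functions. So a polynomial lower bound alone does not give regularity.

### What is new

Theorem A shows that a polynomial lower bound does suffice once the kernel is comparable to *some* translation-invariant one, and that this bound is necessary. Theorems B and C below are quantitative and require only comparability of energies, together with a bound on the symbol. They contain both main theorems of [CK]. Nonlinear equations and the parabolic weak Harnack inequality are not treated here.

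The proof builds balls and cut-off functions from the heat kernel of $\psi$. It works only at a selected sequence of good scales.

Several ingredients are classical: De Giorgi's iteration, Moser's logarithmic estimate, Nash's Fourier argument and the Bakry–Émery semigroup argument. The treatment of tails follows [DK, CK]. Extracting good scales from polynomial growth is familiar from the work of Colding–Minicozzi and Kleiner on harmonic functions. Metrics built from Lévy symbols and densities appear in [JKLS].

## 2. Setting and quantitative results

Let $g_t$ be the probability density with Fourier transform $e^{-t\psi}$, and put
$$\Phi(t)=g_t(0)=\max g_t=(2\pi)^{-d}\int e^{-t\psi}\,d\xi .$$
Except in the proof that (3) implies (1) in Theorem A, we assume that for some $\beta>0$ and $K\ge1$,
$$\Phi(t)\le Kt^{-\beta}\quad(0<t\le1),\qquad \psi(\xi)\le K(1+|\xi|^2).\tag{H}$$
The first bound ensures that $g_t$ exists and is continuous. The second holds for every $\psi$ if $K$ is large.

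Define
$$\delta(x)=\sup_\xi\left(\frac{1-\cos x\cdot\xi}{1+\psi(\xi)}\right)^{1/2},\qquad B_r(x)=\{y:\delta(y-x)<r\},\qquad B_r=B_r(0).$$
Since $\sqrt{1-\cos z}=|e^{iz}-1|/\sqrt2$, the function $\delta$ is subadditive. By the Riemann–Lebesgue lemma $\psi\to\infty$ at infinity, so $\delta$ is continuous. Taking $\xi=\pi x/|x|^2$ gives
$$\delta(x)\ge c(K)\,(|x|\wedge1).\tag{2}$$

Let $I$ be an open interval and $\Omega$ a bounded open set. Let $A$ be as in (1). Let $\mu_t(x,dy)$ be a measurable kernel such that the measure $\mu_t(x,dy)\,dx$ is symmetric for each $t$. By symmetry, this measure does not charge pairs with a coordinate in a given Lebesgue null set. Put
$$\Gamma^t_U(v)(x)=\nabla_Qv\cdot A\nabla_Qv+\frac12\int_U(v(x)-v(y))^2\mu_t(x,dy),\qquad \mathcal E^t_U(v)=\int_U\Gamma_U^t(v)\,dx .$$
We omit $U$ when $U=\mathbb R^d$, and write $\mathcal E^t(u,v)$ for the bilinear form. A superscript $\psi$ denotes the same objects for $\mathcal L^\psi$. Thus $\mathcal E^\psi(v)=(2\pi)^{-d}\int\psi|\hat v|^2$. Let $H$ be the Hilbert space with squared norm $\|v\|_2^2+\mathcal E^\psi(v)$.

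We call $(A,\mu)$ **admissible** if the following hold for all $t\in I$ and $x\in\Omega$.

**(U)** For all $\xi$, $\ \int\big(1-\cos\xi\cdot(y-x)\big)\mu_t(x,dy)\le\Lambda(1+\psi(\xi))$.

**(E)** If $r\le1/\Lambda$ and $B_{\Lambda r}(x)\subset\Omega$, then for all $v\in L^2_{loc}(\mathbb R^d)$ with $\nabla_Qv\in L^2_{loc}(\Omega)$,
$$\mathcal E^\psi_{B_r(x)}(v)\le\Lambda\,\mathcal E^t_{B_{\Lambda r}(x)}(v),\qquad \mathcal E^t_{B_r(x)}(v)\le\Lambda\,\mathcal E^\psi_{B_{\Lambda r}(x)}(v).$$

Every operator (1) is admissible.

Let $\mathcal V$ be the set of bounded measurable $u$ on $I\times\mathbb R^d$ such that $\chi u\in C(I;L^2)\cap L^2_{loc}(I;H)$ for all $\chi\in C_c^\infty(\Omega)$. A function $u\in\mathcal V$ is a **supersolution** with right-hand side $f$ in an open cylinder $J\times U\subset I\times\Omega$ if
$$-\iint u\,\partial_t\varphi+\int\mathcal E^t(u,\varphi)\,dt\ge\iint f\varphi$$
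for all bounded $\varphi\ge0$ in $L^2(I;H)\cap H^1(I;L^2)$ with compact support in $J\times U$. It is a **solution** if equality holds. Elliptic equations are the time-independent case.

Fix $q$ with $\max(1,\beta)<q<\infty$.

**Theorem B.** *Assume (H) and let $(A,\mu)$ be admissible. There is $\gamma=\gamma(\beta,q,\Lambda)>0$ such that every solution in $I\times\Omega$ with $f\in L^\infty(I;L^q(\Omega))$ has a continuous representative there, and*
$$|u(t,x)-u(t',x')|\le C\big(|t-t'|^{1/2}+\delta(x-x')\big)^\gamma\big(\|u\|_{L^\infty(I\times\mathbb R^d)}+\|f\|_{L^\infty(I;L^q(\Omega))}\big)$$
*for all points at distance at least $\ell$ from the complement of $I\times\Omega$. Here $C=C(d,\beta,q,\Lambda,K,\ell)$.*

The modulus $\delta$ is optimal up to the power. Indeed, the functions $\cos(\xi\cdot x)/(1+\psi(\xi))$ show that no modulus better than $\delta^2$ is possible.

**Theorem C.** *Assume (H). Let $(A,\mu)$ be admissible and time-independent, let $\Omega$ be connected, and let $\Omega'\Subset\Omega$ be open and nonempty. Let $0<p<\beta/(\beta-1)_+$. Every time-independent supersolution in $\Omega$ with $u\ge0$ in $\mathbb R^d$ satisfies*
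$$\|u\|_{L^p(\Omega')}\le C\Big(\operatorname*{ess\,inf}_{\Omega'}u+\|f\|_{L^q(\Omega)}\Big),\qquad C=C(\psi,\beta,K,\Lambda,p,q,\Omega,\Omega').$$

The end of Section 7 treats unbounded and sign-changing supersolutions, and shows that the range of $p$ is optimal.

### The setting of [CK] is a special case

In [CK] one has $\psi=\sum c_k|\xi_k|^{\alpha_k}$ and $\Omega=M_1(0)$, where $M_r(x)$ is the box centred at $x$ with half-sides $r^{\alpha_{\max}/\alpha_k}$. Then (H) holds with $\beta=\sum1/\alpha_k$, and $\delta(x)\asymp\max_k(|x_k|\wedge1)^{\alpha_k/2}$. Thus small $\delta$-balls and these boxes contain one another up to constant factors in the radius. So assumption (A2) of [CK] gives (E), with a larger $\Lambda$.

Their cut-off assumption (A3), for a cut-off centred at $x$, gives $\mu(x,M_{2r}(x)^c)\le Cr^{-\alpha_{\max}}$. Hence $\mu(x,\{|y_k-x_k|\ge h\})\le Ch^{-\alpha_k}$ for $h\le1$. Integrating in $h$,
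$$\int\min\{1,\xi_k^2(y_k-x_k)^2\}\,\mu(x,dy)\le C(1+|\xi_k|^{\alpha_k}).$$
Summing over $k$ gives (U).

### Examples covered by Theorem A

* Any symmetric Lévy measure that dominates the measure of [CK] near the origin. No upper bound is needed.
* On $\mathbb R$, the measure with masses $h_n^{-3/2}$ at $\pm h_n$, where $h_n=2^{-2^n}$. For $h_n^{-1}\le|\xi|\le h_{n+1}^{-1}$ we have $\psi(\xi)\ge ch_{n+1}^{1/2}\xi^2\ge c|\xi|$. Yet $\psi(\pi/h_n)/\psi(2\pi/h_n)\to\infty$, so $\psi$ is not comparable to any increasing function of $|\xi|$.
* On $\mathbb R^2$, the symbol $\psi_1(\xi_1)+|\xi_2|^{3/4}$, where $\psi_1$ has Lévy density $|h|^{-3/2}+\sum_nr_n^{-2}1_{\{|h|<r_n\}}$ and $r_n=2^{-3^n}$. Here $\psi_1\asymp r_n^{-1}$ on all of $[r_n^{-1},r_n^{-2}]$. The dominant direction changes infinitely often, and Lebesgue measure is not doubling on the balls $B_r$.

## 3. Energy inequalities

For compact $S\subset\Omega$ and $v\in H$ supported in $S$,
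$$\mathcal E^t(v)+\|v\|_2^2\asymp\|v\|_H^2,\tag{3}$$
with constants depending only on $S,\Omega,\psi,\Lambda$. To see this, cover $S$ by finitely many balls $B_r(x)$ to which (E) applies. Every sufficiently close pair of points, one of them in $S$, lies in one of these balls. The remaining pairs contribute at most $C\|v\|_2^2$, because averaging (U) against a Gaussian in $\xi$ bounds $\int(1\wedge|x-y|^2)\mu_t(x,dy)$.

Write $u=\chi u+(1-\chi)u$ with $\chi=1$ near $S$. Then (3) and the same tail bound show that, for $u\in\mathcal V$, the functional $\varphi\mapsto\int\mathcal E^t(u,\varphi)\,dt$ is continuous on the elements of $L^2(I;H)$ supported in a fixed compact subset of $I\times\Omega$.

A **cut-off** is a continuous $\eta:\mathbb R^d\to[0,1]$, compactly supported in $\Omega$, such that $\Gamma^\psi(\eta)$ is bounded on $\mathbb R^d$ and $\Gamma^t(\eta)$ is bounded on $I\times\Omega$. Write $[\eta]^2$ for the least common essential bound. By symmetry, $\mathcal E^t(\eta)\le2[\eta]^2|\{\eta>0\}|$.

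Below, subscripts $1,2$ denote values at $x,y$, and $|z|_A^2=z\cdot Az$. Time derivatives are distributional.

**Lemma 1.** *Let $u\ge0$ on $J\times\mathbb R^d$ be a supersolution in $J\times U$, and let $\eta$ be a cut-off supported in $U$. Let $G$ be nonincreasing, with Lipschitz derivative, on a closed interval containing the range of $u$. Then*
$$\frac d{dt}\int\eta^2G(u)+\mathcal E^t\big(u,\eta^2G'(u)\big)\le\int|f|\eta^2|G'(u)|.\tag{4}$$

*(a) If $w=(k-u)_+$ and $S_t=\{\eta>0,\ u(t)<k\}$, then*
$$\frac12\frac d{dt}\int\eta^2w^2+\mathcal E^t(\eta w)\le2k^2[\eta]^2|S_t|+k\|f(t)\|_{L^q(U)}|S_t|^{1-1/q}.$$

*(b) If $e^{-G}$ is concave, $v=G(u)$, and $\eta=1$ on an open set $W$, then*
$$\frac d{dt}\int\eta^2v+\mathcal E^t_W(v)\le\mathcal E^t(\eta)+\int|f|\eta^2|G'(u)|.$$

*Proof.* Let $(\cdot)_h$ denote mollification in time by an even kernel. Test with $-(\omega\eta^2G'(u_h))_h$, where $0\le\omega\in C_c^\infty(J)$. The time term equals $\iint\omega'\eta^2G(u_h)$. The test functions are bounded in $L^\infty$ and in $L^2(I;H)$, and converge in $L^2$. Hence they converge weakly in $L^2(I;H)$. Letting $h\to0$ gives (4).

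(a) Take $G(z)=(k-z)_+^2/2$. We have
$$(u_2-u_1)(\eta_1^2w_1-\eta_2^2w_2)\ge(w_1-w_2)(\eta_1^2w_1-\eta_2^2w_2)=(\eta_1w_1-\eta_2w_2)^2-w_1w_2(\eta_1-\eta_2)^2.$$
The last term vanishes unless $x$ or $y$ lies in $S_t$, and $w\le k$. The local integrand equals $|\nabla_Q(\eta w)|_A^2-w^2|\nabla_Q\eta|_A^2$. Integrate and use symmetry.

(b) Put $z=v_1-v_2$. Concavity of $e^{-G}$ gives $G'(u_1)(u_1-u_2)\ge e^z-1$. Therefore
$$(u_1-u_2)\big(\eta_1^2G'(u_1)-\eta_2^2G'(u_2)\big)\ge\eta_1^2(e^z-1)+\eta_2^2(e^{-z}-1)=(\eta_1e^{z/2}-\eta_2e^{-z/2})^2-(\eta_1-\eta_2)^2.$$
On $W\times W$ the first square is at least $z^2$. Since $G''\ge(G')^2$, the local integrand is at least $|\eta\nabla_Qv+\nabla_Q\eta|_A^2-|\nabla_Q\eta|_A^2$. Integrate. ∎

The next two inequalities are standard.

**Lemma 2.** *For $r>0$ and $w\in H\cap L^1$,*
$$\|w\|_2^2\le r\,\mathcal E^\psi(w)+\Phi(r)\|w\|_1^2,\tag{5}$$
$$\iint(w(x)-w(y))^2g_r(x)g_r(y)\,dx\,dy\le4r\int\Gamma^\psi(w)\,g_r .\tag{6}$$

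*Proof.* For (5), use Plancherel's theorem and $1\le r\psi+e^{-r\psi}$.

For (6), let $P_tw=g_t*w$ and suppose first that $w$ has bounded derivatives of all orders. Jensen's inequality and translation invariance give $\Gamma^\psi(P_tw)\le P_t\Gamma^\psi(w)$. Thus
$$\frac d{dt}P_t\big[(P_{r-t}w)^2\big]=2P_t\Gamma^\psi(P_{r-t}w)\le2P_r\Gamma^\psi(w).$$
Integrate over $(0,r)$ and evaluate at the origin. The general case follows by mollification, since $g_r$ is bounded. ∎

## 4. Good scales

Call $s\in(0,1]$ **$n$-good** if
$$\Phi(t)\le(s/t)^n\,\Phi(s)\qquad\text{for all }0<t\le s.$$

**Lemma 3.** *Let $T\le1$ and $0<b<n$. Suppose $\Phi(t)\le R(T/t)^b\Phi(T)$ for $t\le T$. Then there are $n$-good scales $s(\theta)$, $0<\theta\le1$, such that*
$$(\theta^n/R)^{1/(n-b)}\,T\le s(\theta)\le\theta T,\qquad s(\theta\theta')\le\theta's(\theta)\quad(0<\theta'\le1).$$

*Proof.* The function $F(t)=t^n\Phi(t)$ is continuous and tends to $0$ as $t\to0$. Let $s(\theta)$ be the first point at which $F=\theta^nF(T)$. It is $n$-good by construction, and $s(\theta\theta')\le s(\theta)\le T$.

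Since $\Phi$ decreases, $(t/t')^n\le F(t)/F(t')$ for $t\le t'$. This gives both upper bounds. The lower bound follows from $F(t)\le R(t/T)^{n-b}F(T)$. ∎

Fix $N_0$ and $N$, depending only on $\beta$ and $q$, with
$$\max(1,\beta)<N_0<N<q .$$
Every $N_0$-good scale is $N$-good. A constant is **structural** if it depends only on $\beta,q,\Lambda$. In Sections 4 and 5, $c$ and $C$ are structural.

Let $m_s$ be the probability measure proportional to $e^{-s\psi(\xi)}d\xi$. Define
$$\rho_s(x)^2=1-\frac{g_s(x)}{\Phi(s)}=\int(1-\cos x\cdot\xi)\,m_s(d\xi),\qquad D_s(b)=\{\rho_s<b\}.$$
The function $\rho_s$ is even, continuous and subadditive, and tends to $1$ at infinity. Put
$$L=\max\{2^{(N+3)/2},\,8\sqrt{N+1}\},\qquad c_0=\tfrac12(128N)^{-N}.$$

**Lemma 4.** *Let $s$ be $N$-good.*

*(a) $B_{\sqrt s/L}\subset D_s(1/8)\subset D_s(3/4)\subset B_{L\sqrt s}$. In particular, $D_{s'}(3/4)\subset D_s(1/8)$ for every $N$-good $s'\le L^{-4}s$.*

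*(b) $c_0\le\Phi(s)|D_s(1/8)|\le\Phi(s)|D_s(3/4)|\le3$.*

*(c) For $x\in\Omega$,*
$$\int\rho_s(y-x)^2\mu_t(x,dy)+\int\rho_s^2\,d\nu+\|\nabla_Q\rho_s\|_\infty^2\le C/s.$$
*Consequently, a cut-off of the form $\chi\circ\rho_s$ satisfies $[\chi\circ\rho_s]^2\le C\operatorname{Lip}(\chi)^2/s$.*

*Proof.* The maximum of $t^N\Phi(t)$ on $(0,s]$ is attained at $s$, so its derivative there is nonnegative. This says
$$\int\psi\,dm_s=-\Phi'(s)/\Phi(s)\le N/s.\tag{7}$$

(a) By (7), $\rho_s^2\le(N+1)\delta^2/s$. This gives the first inclusion.

For the last inclusion, write $g_s(x)=\int g_{s/2}(y)g_{s/2}(x-y)\,dy$ and use
$$1-\cos x\cdot\xi\le2(1-\cos y\cdot\xi)+2\big(1-\cos(x-y)\cdot\xi\big).$$
We obtain
$$g_s(x)(1-\cos x\cdot\xi)\le4\Phi(s/2)\big(1-e^{-s\psi(\xi)/2}\big)\le2^{N+1}s\,\Phi(s)\,\psi(\xi).$$
On $D_s(3/4)$ we have $g_s\ge\frac7{16}\Phi(s)$. Hence $\delta^2<2^{N+3}s$ there.

(b) The same lower bound on $g_s$, with $\int g_s=1$, gives the upper volume bound. For the lower bound put $r=s/(128N)$. By (7),
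$$\int\rho_s^2\,g_r=\int(1-e^{-r\psi})\,dm_s\le\frac1{128}.$$
Chebyshev's inequality gives $\frac12\le\int_{D_s(1/8)}g_r\le\Phi(r)|D_s(1/8)|$. Finally, $\Phi(r)\le(128N)^N\Phi(s)$.

(c) For the two integrals use Fubini's theorem, (U) and (7). For the gradient use
$$|\rho_s(x+Q^{1/2}e)-\rho_s(x)|^2\le\rho_s(Q^{1/2}e)^2\le\tfrac12|e|^2\int\xi\cdot Q\xi\,dm_s\le\frac{N|e|^2}{2s}.$$
The bound for cut-offs follows from $|\rho_s(x)-\rho_s(y)|\le\rho_s(x-y)$. ∎

Let $\eta_s=\min\{1,(3-8\rho_s)_+\}$. It equals $1$ on $D_s(1/4)$ and has compact support in $D_s(1/2)$. For $N$-good $s$ we have $[\eta_s]^2\le C/s$.

## 5. The growth lemma

**Proposition 5.** *Let $a>0$. There are $\varepsilon,\vartheta\in(0,1)$, depending only on $a,\beta,q,\Lambda$, such that for each $N_0$-good $s$ there is an $N$-good $\sigma\in[\vartheta s,s/4]$ with the following property.*

*Suppose $[-s,0]\times D_s(3/4)\subset I\times\Omega$. Let $u\ge0$ on $(-s,0)\times\mathbb R^d$ be a supersolution in $(-s,0)\times D_s(1/2)$. Assume*
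$$s\,\Phi(s)^{1/q}\,\|f\|_{L^\infty(-s,0;\,L^q(D_s(1/2)))}\le\varepsilon,\tag{8}$$
$$\big|\{u\ge1\}\cap\big((-2\sigma,-\sigma)\times D_\sigma(1/2)\big)\big|\ge a\sigma/\Phi(\sigma).\tag{9}$$
*Then $u\ge\varepsilon$ a.e. on $(-\sigma/2,0)\times D_\sigma(1/8)$. The same holds, with the same $\sigma$, after any translation in space and time.*

*Proof.* We use two parameters, $\theta_2\le L^{-4}$ and $M\ge4$, which are chosen at the end. The constants $c,C$ do not depend on them. Put $k=e^{-M}$ and $\varepsilon=k/2$.

**Step 1: three scales.** Apply Lemma 3 with $T=s$, $R=1$, $b=N_0$ and $n=N$. Set
$$\theta_1=(\Lambda L^2)^{-2},\qquad\tau=s(\theta_1),\qquad\sigma=s(\theta_1\theta_2),\qquad\vartheta=(\theta_1\theta_2)^{N/(N-N_0)}.$$
Then $\tau$ and $\sigma$ are $N$-good, $\tau\le\theta_1s$, and $\vartheta s\le\sigma\le\theta_2\tau$. With $r=\sqrt s/(\Lambda L)$, Lemma 4(a) gives
$$D_\sigma(3/4)\subset D_\tau(1/8),\qquad D_\tau(3/4)\subset B_r\subset B_{\Lambda r}\subset D_s(1/8).$$
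So (E) yields
$$\mathcal E^\psi_{D_\tau(1/2)}\le\Lambda\,\mathcal E^t_{D_s(1/4)}.\tag{10}$$
Since $N<q$, we have $\sigma\Phi(\sigma)^{1/q}\le s\Phi(s)^{1/q}$. Thus (8) also holds with $\sigma$ in place of $s$.

**Step 2: logarithmic estimates.** Let $G_0(z)=z-1-\log z$ for $0<z\le1$, and $G_0(z)=0$ for $z\ge1$. Then $e^{-G_0}$ is concave. Put $v=G_0(u+k)$. We have $0\le v\le M$ and $|G_0'(u+k)|\le1/k$. Moreover $v=0$ where $u\ge1$, and $v\ge M/2$ where $u<k$.

Apply Lemma 1(b) with $\eta_s$. By Lemma 4 and (8), its right-hand side is at most $C/(s\Phi(s))$. Also $0\le\int\eta_s^2v\le3M/\Phi(s)$. Hence
$$\int_{-2\sigma}^{-\sigma}\mathcal E^t_{D_s(1/4)}(v)\,dt\le\frac{CM}{\Phi(s)}\le\frac{CM\vartheta^{-N}}{\Phi(\sigma)}.\tag{11}$$
Now apply Lemma 1(b) with $\eta_\sigma$. The continuous function $V(t)=\Phi(\sigma)\int\eta_\sigma^2v(t)$ satisfies $V'\le C/\sigma$. Hence
$$V(t')\le V(t)+C\qquad(-2\sigma\le t\le t'\le0).\tag{12}$$

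**Step 3: a Poincaré inequality with a small error.** Put $w=\eta_\tau v(t)$ and $D=D_\tau(1/2)$. We have
$$|w(x)-w(y)|\le\min\{\eta_\tau(x),\eta_\tau(y)\}\,|v(x)-v(y)|+M|\eta_\tau(x)-\eta_\tau(y)|.$$
Together with the product rule for $\nabla_Q$, this gives
$$\Gamma^\psi(w)\le2\cdot1_D\,\Gamma_D^\psi(v)+CM^2/\tau .$$
On $D_\sigma(1/2)$ we have $w=v$ and $g_\sigma\ge\frac34\Phi(\sigma)$. Apply (6) with $r=\sigma$. Use $g_\sigma\le\Phi(\sigma)$ and (10) for the first term, and $\int g_\sigma=1$ for the second. For a.e. $t$,
$$\Phi(\sigma)^2\iint_{D_\sigma(1/2)^2}(v(x)-v(y))^2\,dx\,dy\le C\sigma\Phi(\sigma)\,\mathcal E^t_{D_s(1/4)}(v)+CM^2\theta_2.\tag{13}$$
The essential point is that the last term contains no ratio of volumes.

Let $Z(t)=\Phi(\sigma)|\{u(t)\ge1\}\cap D_\sigma(1/2)|$. Restrict $y$ to this set, where $v=0$. By Cauchy–Schwarz and Lemma 4(b), the left side of (13) is at least $Z(t)V(t)^2/3$.

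By (9), the mean of $Z$ over $(-2\sigma,-\sigma)$ is at least $a$. Averaging (13) over this interval and using (11),
$$a\min_{[-2\sigma,-\sigma]}V^2\le C\big(M\vartheta^{-N}+M^2\theta_2\big).$$
Now use (12) and the bound $v\ge M/2$ on $\{u<k\}$. We get
$$Y_0:=\sup_{-\sigma\le t\le0}\Phi(\sigma)\,|\{u(t)<k\}\cap D_\sigma(1/4)|\le C\Big(\frac{\vartheta^{-N}}{aM}+\frac{\theta_2}a\Big)^{1/2}+\frac CM.\tag{14}$$

**Step 4: De Giorgi iteration.** Suppose $h\in H$ vanishes outside a subset of $D_\sigma(1/4)$ of measure at most $Y/\Phi(\sigma)$, where $0<Y\le1/2$. Apply (5) with $r=\sigma(2Y)^{1/N}$. Since $\sigma$ is $N$-good, $\Phi(r)\|h\|_1^2\le\frac12\|h\|_2^2$. Also, by (10) and Lemma 4(c),
$$\mathcal E^\psi(h)\le\mathcal E^\psi_{D_\sigma(1/2)}(h)+\nu(\{\rho_\sigma\ge1/4\})\|h\|_2^2\le\Lambda\mathcal E^t(h)+C\sigma^{-1}\|h\|_2^2 .$$
Therefore
$$\|h\|_2^2\le CY^{1/N}\big(\sigma\mathcal E^t(h)+\|h\|_2^2\big).\tag{15}$$

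For $n\ge0$ set
$$k_n=\tfrac k2(1+2^{-n}),\qquad b_n=\tfrac18(1+2^{-n}),\qquad t_n=-\tfrac\sigma2(1+2^{-n}),$$
$$Y_n=\sup_{t_n\le t\le0}\Phi(\sigma)\,|\{u(t)<k_n\}\cap D_\sigma(b_n)|.$$
The sequence $Y_n$ is nonincreasing. By Lemma 4(c) there are cut-offs $\zeta_n$ that equal $1$ on $D_\sigma(b_{n+1})$, vanish outside $D_\sigma(b_n)$, and satisfy $[\zeta_n]^2\le C4^n/\sigma$.

Assume $0<Y_n\le1/2$, and put $y(t)=k^{-2}\Phi(\sigma)\|\zeta_n(k_n-u(t))_+\|_2^2$. Then $y\le Y_n$ on $[t_n,0]$. Lemma 1(a), (8) and (15) give
$$\sigma y'+cY_n^{-1/N}y\le C4^nY_n^{1-1/q}\qquad\text{on }(t_n,0).$$
For $t\ge t_{n+1}$ it follows, using $e^{-z}\le1/z$, that
$$y(t)\le Y_n\exp\big(-c2^{-n-2}Y_n^{-1/N}\big)+C4^nY_n^{1+1/N-1/q}\le C4^nY_n^{1+1/N-1/q}.$$
Since $k_n-k_{n+1}=2^{-n-2}k$, we obtain
$$Y_{n+1}\le C16^n\,Y_n^{1+1/N-1/q}.$$
The exponent exceeds $1$. So there is a structural $\varepsilon_0\le1/2$ such that $Y_0\le\varepsilon_0$ implies $Y_n\to0$.

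Finally choose $\theta_2$ small, which fixes $\vartheta$. Then choose $M$ large, so that (14) gives $Y_0\le\varepsilon_0$. We conclude that $u\ge k/2=\varepsilon$ a.e. on $(-\sigma/2,0)\times D_\sigma(1/8)$. ∎

## 6. Proofs of Theorems B and A

### Proof of Theorem B

Take $\varepsilon,\vartheta$ from Proposition 5 with $a=c_0/2$, and put $\theta=\vartheta L^{-4}$. These constants are structural.

Translate a point at distance at least $\ell/2$ from the complement of $I\times\Omega$ to the origin. By (2), there is $T=T(\beta,q,K,\ell)\le1$ with $[-T,0]\times B_{L\sqrt T}\subset I\times\Omega$.

Apply Lemma 3 with $b=\beta$, $n=N_0$ and $R=KT^{-\beta}/\Phi(1)$. Note that $\Phi(1)\ge c(d,K)$ by (H). We obtain $N_0$-good scales $s_j=s(\theta^j)$ with
$$s_{j+1}\le\theta s_j,\qquad c_1\theta^{jN_0/(N_0-\beta)}\le s_j\le\theta^jT,\tag{16}$$
where $c_1=c_1(d,\beta,q,K,\ell)>0$.

Let $\sigma_j$ be the scale that Proposition 5 associates with $s_j$. Put $\mathcal C_j=(-s_j,0)\times D_{s_j}(3/4)$. Since $s_{j+1}\le L^{-4}\sigma_j$, Lemma 4(a) gives
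$$\mathcal C_{j+1}\subset(-\sigma_j/2,0)\times D_{\sigma_j}(1/8),\qquad D_{s_j}(3/4)\subset D_{s_i}(1/8)\quad(i<j).\tag{17}$$

Write $\|f\|$ for the norm in $L^\infty(I;L^q(\Omega))$. Set
$$\omega_0=2\|u\|_\infty+4K^{1/q}\|f\|/\varepsilon,\qquad\omega_j=\lambda^j\omega_0 .$$
We may assume $\omega_0>0$. The structural number $\lambda<1$ is fixed below, subject to $\lambda\ge\max\{1-\varepsilon/2,\ \theta^{1-\beta/q}\}$.

We construct nested intervals $J_j=[l_j,l_j+\omega_j]$ such that $u\in J_j$ a.e. on $\mathcal C_j$. Start with $J_0=[-\omega_0/2,\omega_0/2]$, which contains the values of $u$ a.e. on all of $I\times\mathbb R^d$.

Suppose $J_0,\dots,J_j$ have been constructed. The two functions
$$2(u-l_j)/\omega_j,\qquad 2(l_j+\omega_j-u)/\omega_j$$
have sum $2$. So one of them, call it $w$, is at least $1$ on at least half of $(-2\sigma_j,-\sigma_j)\times D_{\sigma_j}(1/2)$. By Lemma 4(b), $w_+$ satisfies (9).

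Since $w\ge0$ on $\mathcal C_j$, the function $w_+=w+w_-$ is a supersolution in $(-s_j,0)\times D_{s_j}(1/2)$ with right-hand side
$$\pm\frac{2f}{\omega_j}-\mathcal T,\qquad\mathcal T(t,x)=\int w_-(t,y)\,\mu_t(x,dy).$$
We check (8). For the first term, (H) and (16) give
$$s_j\Phi(s_j)^{1/q}\,\frac{2\|f\|}{\omega_j}\le\frac{2K^{1/q}\|f\|}{\omega_0}\Big(\frac{\theta^{1-\beta/q}}\lambda\Big)^j\le\frac\varepsilon2 .$$

If $j=0$, then $\mathcal T=0$. Otherwise let $t\in(-s_j,0)$, $x\in D_{s_j}(1/2)$ and $y\notin D_{s_j}(3/4)$. Let $i\in\{1,\dots,j\}$ be the first index with $y\notin D_{s_i}(3/4)$. Up to null sets, $u(t,y)\in J_{i-1}$, so $w_-(t,y)\le2(\lambda^{i-1-j}-1)$. By (17), $\rho_{s_i}(y-x)\ge1/4$. By Lemma 4(c), the set of such $y$ has $\mu_t(x,\cdot)$-measure at most $C/s_i\le C\theta^{j-i}/s_j$. Thus
$$s_j\mathcal T\le C\sum_{m\ge0}(\lambda^{-m-1}-1)\theta^m\qquad\text{a.e.},$$
with $C$ structural.

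The sum tends to $0$ as $\lambda\uparrow1$. Fix $\lambda$ so that the right side is at most $\varepsilon/6$. By Lemma 4(b), $\mathcal T$ then contributes at most $\varepsilon/2$ to (8).

Proposition 5 and (17) give $w\ge\varepsilon$ on $\mathcal C_{j+1}$. So on $\mathcal C_{j+1}$ the values of $u$ lie in a subinterval of $J_j$ of length $(1-\varepsilon/2)\omega_j\le\omega_{j+1}$. This completes the induction.

Define $\gamma$ by $\lambda=\theta^{\gamma N_0/(2(N_0-\beta))}$. It is structural. Given $r\le\sqrt{s_0}/L$, take the largest $j$ with $L^2r^2\le s_j$. Then $(-r^2,0)\times B_r\subset\mathcal C_j$ and $s_{j+1}<L^2r^2$. By (16),
$$\operatorname*{ess\,osc}_{(-r^2,0)\times B_r}u\le\lambda^j\omega_0\le C(d,\beta,q,\Lambda,K,\ell)\,r^\gamma\omega_0 .$$

These cylinders are open, and the estimate holds at every base point considered. Two points with $|t-t'|^{1/2}+\delta(x-x')<r/2$ lie in a common translate of such a cylinder. This gives the continuous representative and the estimate for nearby points. For other pairs, the estimate follows from boundedness. ∎

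### Proof of Theorem A

Assume statement 1. Necessarily $\alpha\le2$. Then (H) holds with $\beta=d/\alpha$. Since $1-\cos z\le2|z|^\alpha$, we have $\delta(x)\le C|x|^{\alpha/2}$. So Theorem B gives statement 2. Statement 3 is a special case of statement 2.

Suppose statement 1 fails. Then there are $\xi_n$ with $|\xi_n|\ge2^{n^2}$ and $1+\psi(\xi_n)\le|\xi_n|^{1/n}$. Put
$$u(x)=\sum_{n\ge1}2^{-n}\,\frac{\cos\xi_n\cdot x}{1+\psi(\xi_n)}.$$
We have $\Gamma^\psi(\cos(\xi\cdot x))\le\psi(\xi)$, so the series converges uniformly and locally in energy. Thus $u$ is a bounded continuous weak solution of $-\mathcal L^\psi u=f$ with $|f|\le1$.

Every term of $u(0)-u(x)$ is nonnegative. At $x_n=\pi\xi_n/|\xi_n|^2$ we therefore have
$$u(0)-u(x_n)\ge2^{-n}|\xi_n|^{-1/n}\ge(|x_n|/\pi)^{2/n}.$$
Hence $u$ is not Hölder continuous of any order at $0$, and statement 3 fails. ∎

## 7. Proof of Theorem C

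In this section constants may depend on the data listed in Theorem C. Primes on exponents denote Hölder conjugates.

We use the following form of the lemma of Bombieri and Giusti; see [SC, Lemma 2.2.6].

> Let $(U_b)_{1\le b\le2}$ be increasing sets of finite positive measure, and let $w>0$ be bounded and measurable. Suppose that
> $$\|w\|_{L^p(U_b)}\le\big(C_1(\bar b-b)^{-m}\big)^{1/r}\|w\|_{L^r(U_{\bar b})}$$
> for all $1\le b<\bar b\le2$ and $0<r\le p/2$. Suppose also that $|U_2\cap\{\log w>\lambda\}|\le C_1/\lambda$ for all $\lambda>0$. Then $\|w\|_{L^p(U_1)}\le C(C_1,m,p,|U_2|)$.

Enlarging $\Omega'$, we may assume it is connected. Let $5\ell=\operatorname{dist}(\Omega',\partial\Omega)$ and $U_b=\{x:\operatorname{dist}(x,\Omega')<b\ell\}$. For $1\le b<\bar b\le4$ there is a Lipschitz cut-off $\zeta$ that equals $1$ on $U_b$, vanishes outside $U_{\bar b}$, and has $[\zeta]^2\le C(\bar b-b)^{-2}$.

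Add $\|f\|_q+\epsilon$ to $u$, with $\epsilon>0$ arbitrary, and multiply by a constant. It then suffices to prove $\|u\|_{L^p(\Omega')}\le C$ under the normalisation
$$\operatorname*{ess\,inf}_{\Omega'}u=1,\qquad\inf_{\mathbb R^d}u>\|f\|_q .$$
In particular, $\|f\|_q\le1$ and $\|f/u\|_q\le1$.

Choose $\kappa$ with $\max(p,q')<\kappa<\beta/(\beta-1)_+$. Then $\kappa'>\beta$, so
$$\int(1+\psi)^{-\kappa'}d\xi=C\int_0^\infty t^{\kappa'-1}e^{-t}\Phi(t)\,dt<\infty .$$
The Hausdorff–Young and Hölder inequalities, together with (3), give
$$\|h\|_{2\kappa}^2\le C\big(\mathcal E(h)+\|h\|_2^2\big)\qquad\text{for }h\in H\text{ supported in }\overline{U_4}.\tag{18}$$

**Step 1.** *For each $a_1>0$ there is $k$, depending only on $a_1$ and the data, such that $|\{u\ge k\}\cap U_3|\le a_1$.*

By Lemmas 3 and 4 and (2), we can fix an $N_0$-good $s$ with $D_s(3/4)\subset\{|x|<\ell\}$. Take $\varepsilon,\sigma$ from Proposition 5 with $a=c_0\min(1,a_1/|U_4|)$. The function $u/k'$ satisfies (8) whenever $k'\ge K^{1/q}/\varepsilon$.

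Suppose $E=\{u\ge k\}\cap U_3$ has measure greater than $a_1$. Since
$$\int_{U_4}|E\cap(x+D_\sigma(1/2))|\,dx=|E|\,|D_\sigma(1/2)|,$$
the function $u/k$ satisfies (9) around some $x\in U_4$. For $k$ large, Proposition 5 gives $u\ge\varepsilon k$ on $x+D_\sigma(1/8)$.

If $y\in U_4$ and $\rho_\sigma(x-y)<1/8$, then $x+D_\sigma(1/8)\subset y+D_\sigma(1/2)$. By Lemma 4(b), we can apply the proposition to $u/(\varepsilon k)$ around $y$, and continue in this way.

The set $U_4$ is bounded and connected, and $D_\sigma(1/8)$ is a neighbourhood of $0$. So there is $n$, independent of $u$ and $x$, such that at most $n$ applications reach any point of $\Omega'$. With $k=2K^{1/q}\varepsilon^{-n}$, all these applications are permitted. They give $u\ge2$ a.e. on $\Omega'$, a contradiction.

**Step 2.** *For a suitable $k$, we have $|U_2\cap\{\log(u/k)>\lambda\}|\le\lambda^{-2}$ for all $\lambda>0$.*

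Let $v=\log(u/k)$. Lemma 1(b) with $G=-\log$ gives $\mathcal E_{U_3}(v)\le C$. Set
$$\lambda_n=\lambda(1-2^{-n}),\qquad b_n=2+2^{-n},\qquad Y_n=|U_{b_n}\cap\{v>\lambda_n\}|,$$
$$h_n=\min\Big\{1,\frac{(v-\lambda_n)_+}{\lambda_{n+1}-\lambda_n}\Big\}.$$
Let $\zeta_n$ be the cut-off between $U_{b_{n+1}}$ and $U_{b_n}$. The product rule and symmetry give
$$\mathcal E(\zeta_nh_n)\le2\mathcal E_{U_{b_n}}(h_n)+4[\zeta_n]^2\int_{U_{b_n}}h_n^2\le C4^n(\lambda^{-2}+Y_n).$$
By (18), $Y_{n+1}^{1/\kappa}\le C4^n(\lambda^{-2}+Y_n)$, with $C$ independent of $k$ and $\lambda$.

Suppose $Y_n>\lambda^{-2}$ for all $n$. Then $Y_{n+1}\le(2C4^n)^\kappa Y_n^\kappa$. This forces $Y_n\to0$ once $Y_0\le a_1$, for a small $a_1$ depending only on the data. Choose $k$ by Step 1 for this $a_1$. We reach a contradiction, so some $Y_n\le\lambda^{-2}$, and the claim follows.

**Step 3: reverse Hölder inequalities.** Let $0<r\le p/\kappa<1$ and $w=u^{r/2}$. Let $\zeta$ be the cut-off between $U_b$ and $U_{\bar b}$.

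Bernoulli's inequality gives $z^{2/r}\ge z\big(1+(2/r-1)(z-1)\big)$. Taking $z=w_2/w_1$,
$$ru_1^{r-1}(u_2-u_1)\ge w_2^2-w_1^2+(1-r)(w_2-w_1)^2.$$
Hence $X=-r(u_1-u_2)(\zeta_1^2u_1^{r-1}-\zeta_2^2u_2^{r-1})$ satisfies
$$X\ge(\zeta_1^2-\zeta_2^2)(w_2^2-w_1^2)+(1-r)(\zeta_1^2+\zeta_2^2)(w_1-w_2)^2.$$
If $\zeta_1,\zeta_2>0$, Young's inequality gives
$$X\ge c(\zeta_1w_1-\zeta_2w_2)^2-C(\zeta_1-\zeta_2)^2\big(w_1^21_{\{\zeta_1>0\}}+w_2^21_{\{\zeta_2>0\}}\big),$$
uniformly in $r$. If $\zeta_2=0$, the same bound follows directly from $X\ge-\zeta_1^2w_1^2$. The case $\zeta_1=0$ is symmetric.

The corresponding local integrand is
$$\tfrac{4(1-r)}r\,\zeta^2|\nabla_Qw|_A^2-4\zeta w\,\nabla_Qw\cdot A\nabla_Q\zeta\ \ge\ c|\nabla_Q(\zeta w)|_A^2-Cw^2|\nabla_Q\zeta|_A^2 .$$
Apply (4) with $G(z)=-z^r$, and use (18) and $\|f/u\|_q\le1$. We get
$$\|\zeta w\|_{2\kappa}^2\le C(\bar b-b)^{-2}\int_{U_{\bar b}}w^2+C\|\zeta w\|_{2q'}^2 .$$
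Since $1<q'<\kappa$, interpolation between $L^2$ and $L^{2\kappa}$ absorbs the last term. Therefore
$$\|u\|_{L^{\kappa r}(U_b)}\le\big(C(\bar b-b)^{-2}\big)^{1/r}\|u\|_{L^r(U_{\bar b})}.$$

Now let $0<r\le p/2$, and choose $n\ge1$ with $r_0:=p\kappa^{-n}\le r<\kappa r_0$. Iterate the last inequality with exponents $r_0\kappa^i$ and gaps $2^{-i-1}(\bar b-b)$, for $0\le i<n$. The series $\sum(i+1)\kappa^{-i}$ converges, and $1/r_0\le\kappa/r$. Passing from $r_0$ to $r$ by Hölder's inequality, we obtain
$$\|u\|_{L^p(U_b)}\le\big(C(\bar b-b)^{-2\kappa\kappa'}\big)^{1/r}\|u\|_{L^r(U_{\bar b})}\qquad(1\le b<\bar b\le2).$$

This is the first hypothesis of the Bombieri–Giusti lemma for $u/k$. Step 2 gives the second, because $\min(|U_2|,\lambda^{-2})\le|U_2|^{1/2}/\lambda$. Hence $\|u\|_{L^p(U_1)}\le Ck$. ∎

**Unbounded and sign-changing supersolutions.** In [CK], $u$ is a finite-energy supersolution that is nonnegative only in $M_1$ and may be unbounded. Then $u_+$ is a supersolution with right-hand side $\tilde f=f-\int u_-(y)\,\mu(\cdot,dy)$.

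Let $\Theta$ be smooth, bounded and concave on $[0,\infty)$, with $\Theta(0)=0$, $0\le\Theta'\le1$ and $\Theta''$ bounded. Concavity gives, for bounded test functions $\varphi\ge0$,
$$\mathcal E(\Theta(u_+),\varphi)\ge\mathcal E(u_+,\Theta'(u_+)\varphi)\ge-\int|\tilde f|\varphi .$$
Apply Theorem C to $\Theta(u_+)$ with $\Omega=M_{15/16}$ and $\Omega'=M_{1/2}$, and let $\Theta$ increase to the identity. This gives the weak Harnack inequality of [CK], including its tail term, for every $p<\beta/(\beta-1)_+$ in place of some small $p_0$.

**Optimality of the range of $p$.** Let $\psi=\sum|\xi_k|^{\alpha_k}$ with $\beta=\sum1/\alpha_k>1$. The bounded supersolutions $\int_\epsilon^\infty g_t\,dt$, with $f=0$, increase to the locally integrable function $\int_0^\infty g_t\,dt$. This function is homogeneous of degree $1-\beta$ under the dilations $x_k\mapsto\lambda^{1/\alpha_k}x_k$, whose Jacobian is $\lambda^\beta$. So it is not in $L^{\beta/(\beta-1)}$ near $0$, and Theorem C fails at $p=\beta/(\beta-1)$.
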